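\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{problem}[definition]{Problem}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\def\bt{\mathbf{t}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\bz{\mathbf{z}}
\def\eps{\varepsilon}
\def\Lip{\operatorname{Lip}}
\def\supp{\operatorname{supp}}
\def\PSL{\mathrm{PSL}_2(\R)}

\title[Almost exponential mixing without the Bernoulli property]
{Almost exponential mixing and the central limit theorem for smooth non Bernoulli systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

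\begin{document}

\begin{abstract}
We construct $C^\infty$ volume preserving diffeomorphisms which are mixing of all orders at rate $e^{-n^\beta}$ for every $\beta<1$, satisfy the classical Central Limit Theorem for all H\"older observables, and have either one of the following properties:
\begin{itemize}
\item $K$ but not Bernoulli;
\item zero topological entropy.
\end{itemize}
The second example is the time one map of a flow. In particular, exponential mixing cannot be replaced by any stretched exponential rate in the theorem of Dolgopyat, Kanigowski and Rodriguez Hertz that exponential mixing implies Bernoulli.
\end{abstract}

\maketitle
\tableofcontents

\part{Results}

\section{Fast mixing and partial chaos}

A smooth system may pass some of the usual tests of randomness and fail others. The speed of mixing is one of the strongest such tests: an exponentially mixing volume preserving diffeomorphism is Bernoulli, and so has positive entropy \cite{DKRH}. On the other hand, Dolgopyat, Dong, Kanigowski and N\'andori \cite[Theorem 1.3]{DDKN} found for each $m$ a diffeomorphism which mixes at rate $n^{-m}$, is $K$, satisfies the Central Limit Theorem (CLT), and is not Bernoulli.\footnote{Numbers of statements in \cite{DDKN} refer to the arXiv version of June 2020.} The purpose of this paper is to treat the range between polynomial and exponential rates.

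Let $F^t$, with $t\in\Z$ or $t\in\R$, be a smooth system on a closed manifold $M$ preserving a smooth probability measure $\zeta$.

\begin{definition}
$F$ satisfies the {\em classical CLT} if for every H\"older function $a$ of zero mean $N^{-1/2}\sum_{n<N}a\circ F^n$ converges in law to a centered normal variable of variance $\sigma^2(a)$, and $\sigma^2(a)>0$ for some smooth $a$. For flows the sum is replaced by an integral.
\end{definition}

\begin{definition}
$F$ is {\em almost exponentially mixing} if for all $m\ge2$, $\alpha\in(0,1]$ and $\beta\in(0,1)$ there is $C$ such that
\begin{equation}\label{AEM}
\Big|\int\prod_{j=1}^m a_j\circ F^{t_j}\,d\zeta-\prod_{j=1}^m\zeta(a_j)\Big|
\le Ce^{-\Delta^\beta}\prod_{j=1}^m\|a_j\|_{C^\alpha},\qquad \Delta=\min_{i\ne j}|t_i-t_j|,
\end{equation}
for all times $t_j$ and all $\alpha$-H\"older functions $a_j$. For $\alpha=1$ we use the Lipschitz norm.
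\end{definition}

Our main results are the following.

\begin{theorem}\label{ThK}
There is a $C^\infty$ volume preserving diffeomorphism of a closed manifold which is almost exponentially mixing, satisfies the classical CLT, and is $K$ but not Bernoulli.
\end{theorem}

Even positive entropy does not follow from such rates.

\begin{theorem}\label{ThZE}
There is a $C^\infty$ volume preserving flow $\Phi^t$ of zero topological entropy on a closed manifold such that the flow and each of the maps $\Phi^t$, $t\neq0$, are almost exponentially mixing and satisfy the classical CLT.
\end{theorem}

Each theorem gives a positive answer to the question, posed in \cite[\S1.2]{DKRH}, whether there is a non Bernoulli diffeomorphism with stretched exponential mixing. Theorem \ref{ThZE} also solves parts (a) and (b) of \cite[Problem 5.4]{DDKN}, for all $m$ by a single map. Most of the work goes into Theorem \ref{ThZE}. The map of Theorem \ref{ThK} is a generalized $T,T^{-1}$ transformation with $\Phi$ in the fiber.

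\section{Background and method}

\subsection{Previous results}
The first smooth $K$ but not Bernoulli maps are due to Katok \cite{Kat}. The examples of \cite{DDKN} reach any prescribed polynomial rate, on manifolds whose dimension grows with the rate. To our knowledge, no smooth non Bernoulli system with superpolynomial mixing was known; see \cite{Dou} for a recent discussion.

The classical CLT at zero entropy was obtained in \cite{DDKN} for $C^r$ diffeomorphisms with $r$ finite, and by Dolgopyat, Fayad and Kanigowski \cite{DFK} for analytic flows. Recently Colbrook and Stepaniants \cite{CS} obtained it, for $C^5$ observables, for an analytic flow of zero topological entropy in dimension five and for its time one map. These theorems assert no rate of mixing. What is new in Theorem \ref{ThZE} is the rate, from which the CLT follows for all H\"older observables. Unlike the examples in \cite[Theorem 1.3]{DDKN} and \cite{DFK,CS}, ours are only $C^\infty$, and their dimension is large ($288$ and $290$).

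\subsection{Outline of the construction}
As in the method of Anosov and Katok \cite{AK}, $\Phi$ is a limit of flows conjugate to an isometric flow $R^t$. In that method convergence comes from Liouville rotation numbers, which produce long periods of rigidity. Here $R^t$ is fixed and Diophantine, and convergence has another source.

The phase space is a product of homogeneous spaces. We arrange that every $R$-orbit regularly crosses regions where the current conjugacy contracts a horocycle direction by $e^{-L_k}$. A perturbation of size $e^{o(L_k)}$ in that direction, supported in such a region, is $C^\infty$ small in the original coordinates. We use these perturbations for two purposes. They build the next contracting regions, with $L_{k+1}\gg L_k$. They also translate one third of the coordinates along long horocycles, by random amounts depending on the other coordinates. Three consecutive stages randomize all the coordinates. Stage $k$ acts on a time scale $T_k$ with $L_k=o(T_k)$, which gives zero entropy, and $L_k=T_k^{1-o(1)}$, which gives the rate.

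Several ideas are borrowed. That hyperbolicity amplifies a small perturbation enough to cancel Lyapunov exponents goes back to Ma\~n\'e and Bochi \cite{Bo}; for smooth quasiperiodic cocycles see Wang and You \cite{WY}, who build on Young \cite{Yo}. The use of homogeneous fibers is inspired by \cite{DDKN}, and random choices were used to obtain mixing at zero entropy by Ornstein \cite{Or}. The CLT is derived by the cumulant method as in \cite{BG}. The induction in Section \ref{ScK} is modelled on \cite{Kal} and \cite[Part 3]{DDKN}.

\subsection{Related questions}
Our method does not settle the following.

\begin{problem}
Do Theorems \ref{ThK} and \ref{ThZE} hold in the analytic category?
\end{problem}

\begin{problem}
Is every subexponential rate of mixing, for instance $e^{-n/\ln n}$, compatible with zero entropy?
\end{problem}

\part{Construction of the flow}

\section{The homogeneous model}

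Let $G=\PSL^4$ and let $\Gamma<G$ be a torsion free irreducible cocompact lattice. Let $Y=G/\Gamma$, with Haar probability measure $\nu$. Let $K\cong\T^2$ be the product of the rotation subgroups of the last two factors. Give $Y$ the metric induced by a right invariant metric on $G$ which is also left $K$-invariant. Then $K$ acts on $Y$ freely and isometrically. Let $R^t$ be a linear flow in $K$ with golden mean slope. For all $y\in Y$, $t\ne0$ and $T\ge1$,
\begin{equation}\label{Dioph}
d(R^ty,y)\ge c\min(|t|,|t|^{-1}),\qquad R^{[0,T]}y\text{ is $C/T$-dense in }Ky.
\end{equation}
The first two factors of $G$ commute with $R^t$. In either of them write
$$
g_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_s=\exp(sU^+)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
v_s=\exp(sU^-)=\begin{pmatrix}1&0\\s&1\end{pmatrix}.
$$
Thus $\mathrm{Ad}(g_t)U^\pm=e^{\pm t}U^\pm$. The next lemma is standard.

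\begin{lemma}\label{LmHoro}
There are $C,c>0$ such that, in either factor, for all $y\in Y$, $N\ge1$ and Lipschitz $a$,
$$\Big|\frac1N\int_0^Na(u_sy)\,ds-\nu(a)\Big|\le CN^{-c}\Lip(a).$$
\end{lemma}

\begin{proof}
By \cite{KS} each simple factor of $G$ has a spectral gap on $L^2_0(Y)$, so $g_t$ mixes exponentially on smooth functions. We apply the thickening argument of \cite{KM}. Write $u_sy=g_tu_{s/N}y_0$ with $t=\ln N$. The line $\R U^+$ has a complementary subalgebra which $g_t$ does not expand. Smooth out the ends of the arc $u_{[0,1]}y_0$, thicken it along this subalgebra, and mollify $a$, all at scale $\eps$. This changes the average by $O(\eps\Lip(a))$ and turns it into a correlation of smooth functions, at the cost of a factor $\eps^{-C}$ in the norms. Take $\eps$ to be a small power of $1/N$.
\end{proof}

Our phase space is $Z=Y^{24}$, with $\zeta=\nu^{24}$. The flow $R^t$ acts on all the coordinates, and $X$ denotes its generator. Split the coordinates into three {\em blocks} $I_0,I_1,I_2$ of eight, indexed modulo $3$. At stage $k$ we call $I_k$ the {\em fiber} and $I_{k+1}\cup I_{k+2}$ the {\em base}.

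A {\em channel} is a pair $\iota=(i,e)$, where $i$ is a coordinate and $e\in\{1,2\}$. It determines an action of $\PSL$ on $Z$, namely that of the $e$-th factor of $G$ on $z_i$. For $U\in\mathfrak{sl}_2(\R)$ let $U_\iota$ be the corresponding vector field. If $B:Z\to\PSL$ is smooth and independent of $z_i$, let $[B]_\iota$ be the map that acts on $z$ by $B(z)$ in the channel $\iota$. It is a volume preserving diffeomorphism, and
\begin{equation}\label{Push}
([B]_\iota)_*X=X+\big((XB)B^{-1}\big)_\iota.
\end{equation}

We use the scales
$$
L_k=2^{k^2},\qquad T_k=(k!)^3L_k,\qquad N_k=e^{L_k/k},\qquad \delta_k=e^{-L_k/k^2}.
$$
The construction starts at a large index $k_0$, and $k$ is always assumed large. Constants do not depend on $k$ or on the random variables introduced below.

For a sequence of functions, vector fields or maps we write $f_k\prec M_k$ if $\|f_k\|_{C^r}\le e^{C_rM_k}$ for every $r$. This relation is preserved by products and compositions of boundedly many terms. By Cramer's rule it is also preserved by inverting a volume preserving diffeomorphism. If $B\prec M_k$, in terms of matrix entries, then $[B]_\iota\prec M_k$.

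\section{One stage of the construction}

\subsection{Stations}
The following lemma is proven in Section \ref{ScTubes}.

\begin{lemma}\label{LmTubes}
There is $A_0$ such that for each $k$ there are hypersurfaces $\Sigma_j\subset Z$ and functions $\rho_j\in C_c^\infty(\Sigma_j,[0,1])$, indexed by the base coordinates $j$, with the following properties.
\begin{enumerate}
\item[(a)] The map $(w,\tau)\mapsto R^\tau w$ is a diffeomorphism of $\bigsqcup_j\Sigma_j\times(0,18T_k)$ onto an open set. The image of the $j$-th piece is called the $j$-th {\em tube}.
\item[(b)] For each $j$, every $R$-orbit segment of length $A_0T_k$ meets $\{\rho_j=1\}$.
\item[(c)] $\Sigma_j$ and $\rho_j$ depend only on the coordinates in $I_{k+1}\setminus\{j\}$.
\item[(d)] On the tubes, the derivatives of order $r\ge1$ of $w$, $\tau$ and $\rho_j(w)$ are at most $C_rT_k^r$.
\end{enumerate}
\end{lemma}

Put $A=A_0+20$. We take $k_0$ so large that $200AT_k\le T_{k+1}$ for $k\ge k_0$.

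Cut the $j$-th tube into $18$ consecutive open pieces of time length $T_k$, called {\em $k$-stations}. Assign the first $16$ to the $16$ fiber channels, and the last two to the channels $(j,1)$ and $(j,2)$. Thus the $k$-stations are disjoint, every channel has at least one, and a station of the channel $(i,e)$ depends only on the coordinates in $I_{k+1}\setminus\{i\}$. From now on a point of a station is written as $R^\tau w$, where $w$ is its {\em entry point} to that station and $0<\tau<T_k$.

Fix smooth functions $\chi_1,\dots,\chi_6:[0,1]\to[0,1]$ vanishing near $0$, with $\chi_1=1$ near $1$ and $\chi_{n+1}=1$ near $\supp\chi_n$. Composing with $\rho_j$, we regard them as functions on the tubes which are constant along the flow.

Fix disjoint closed intervals $J_1<\dots<J_5$ in $(\frac14,\frac34)$. Let $\sigma_n:[0,1]\to[0,1]$ be smooth, equal to $0$ to the left of $J_n$ and to $1$ to the right of $J_n$. Choose smooth functions $\bar\Lambda,\bar\kappa$ with values in $[-1,1]$ such that
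\begin{itemize}
\item $\supp\bar\Lambda\subset(\frac14,\frac34)$, $\bar\Lambda=1$ near $J_1\cup J_3$, and $\bar\Lambda=-1$ near $J_2\cup J_4\cup J_5$;
\item $\supp\bar\kappa\subset(\frac1{10},\frac9{10})$, and $\bar\kappa=1$ on $[\frac15,\frac45]$.
\end{itemize}
On the $k$-stations of the channel $\iota$ set
$$
\Lambda^k_\iota=L_k\,\chi_5\,\bar\Lambda(\tau/T_k),\qquad \kappa^k_\iota=\chi_6\,\bar\kappa(\tau/T_k),
$$
and extend these functions by zero. Define
$$\gamma_k=\prod_\iota\,[g_{\Lambda^k_\iota}]_\iota.$$
Each factor is supported in the stations of its own channel and preserves them. So the factors commute, and $\gamma_k$ changes at most one coordinate of any given point. Also $\gamma_k\prec L_k$.

\subsection{The transition from $\gamma_k$ to $\gamma_{k+1}$}
Let $\cS$ be a $k$-station of a fiber channel, lying in the $j$-th tube. On the product of the base coordinates other than $j$, take a smooth nonnegative partition of unity $\{\pi\}$ of bounded multiplicity, with supports of diameter at most $\delta_k$ and $\|\pi\|_{C^r}\le C_r\delta_k^{-r}$. Put
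$$\Xi_\cS=N_k\sum_\pi\xi_{\cS,\pi}\,\pi,$$
where the {\em variables} $\xi_{\cS,\pi}$ of all stages are independent and uniform on $[0,1]$. For stations of base channels put $\Xi_\cS=0$.

Fix a channel $\iota$. Let $(\chi,\chi')=(\chi_3,\chi_4)$ if $\iota$ is a fiber channel, and $(\chi,\chi')=(\chi_1,\chi_2)$ otherwise. Along each $R$-orbit we carry two numbers $(\phi,\ell)$. They stay constant between passages through the $k$-stations of $\iota$. A passage through $\cS$ with entry point $w$ changes them from $(\phi^-,\ell^-)$ to
\begin{equation}\label{Update}
\phi^+=(1-\chi)\phi^-+\chi\,\Xi_\cS(w),\qquad \ell^+=(1-\chi)\ell^-+\chi\,\Lambda^{k+1}_\iota(w).
\end{equation}
A passage with $\chi=1$ erases the old values. Hence, by Lemma \ref{LmTubes}(b), this rule determines $\phi$ and $\ell$ uniquely. Their values at $z$, and the values $\phi^\pm,\ell^\pm$ if $z$ is in a station, are convex combinations of at most $A$ values of $\Xi_\cS$, respectively $\Lambda_\iota^{k+1}$, at entry points on $R^{[-AT_k,0]}z$.

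Outside the $k$-stations of $\iota$ set $B_\iota=u_\phi g_\ell$. Inside them set
\begin{equation}\label{Word}
B_\iota(R^\tau w)=W\,u_{\phi^-}g_{\ell^-},\qquad
W=u_{\sigma_5b}\;u_{\sigma_4(\lambda-1)}\;v_{\sigma_3\omega}\;u_{\sigma_2(\lambda^{-1}-1)}\;v_{-\sigma_1\omega\lambda},
\end{equation}
where $\sigma_n=\sigma_n(\tau/T_k)$ and
$$\lambda=e^{(\ell^+-\ell^-)/2},\qquad b=\phi^+-\lambda^2\phi^-,\qquad \omega=\chi'\,\kappa^{k+1}_\iota(w).$$
Finally let $B'_\iota=B_\iota\,g_{-\Lambda^{k+1}_\iota}$. By $\supp B_\iota$ we mean the closure of $\{B_\iota\ne1\}$.

\begin{lemma}\label{LmB}
Let $\iota=(i,e)$.
\begin{enumerate}
\item[B1.] $B_\iota$ is smooth and depends only on the base coordinates other than $i$. Moreover $B'_\iota\prec L_k/k$.
\item[B2.] $(XB_\iota)B_\iota^{-1}=f_\iota^+U^++f_\iota^-U^-$, where $f^\pm_\iota\prec L_k/k$ and $\Lambda^k_\iota=\mp L_k$ near $\supp f_\iota^\pm$.
\item[B3.] If $\iota$ is a base channel, then $B_\iota$ is not random. For $z\in\supp B_\iota$ the segment $R^{[-AT_k,0]}z$ lies in a $(k+1)$-station of $\iota$.
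\item[B4.] If $\iota$ is a base channel and $\iota'$ is a fiber channel, then $B_{\iota'}$ is independent of $z_i$ on $\{f^\pm_\iota\neq0\}$.
\item[B5.] If $\iota$ is a fiber channel, then at each $z$ we have $B'_\iota(z)=E\,u_\psi\,E'$. Here $E,E'$ are not random, $\|E\|\le e^{CL_k/k^3}$, and $\psi$ is a linear form in the variables with some coefficient at least $N_k^{1/2}$. A variable $\xi_{\cS,\pi}$ occurs in $\psi$ only if $\cS$ belongs to $\iota$ and $\pi$ is nonzero somewhere on $R^{[-AT_k,0]}z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda\ne1$, then $\chi\ne0$ and $\Lambda_\iota^{k+1}$ is nonzero somewhere on $R^{[-AT_k,0]}w$. Hence $\omega=1$. Direct multiplication gives
$$u_{\lambda-1}\,v_1\,u_{\lambda^{-1}-1}\,v_{-\lambda}=\mathrm{diag}(\lambda,\lambda^{-1}).$$
If $\lambda=1$, then $v_\omega v_{-\omega}=1$. In both cases, once $\sigma_1=\dots=\sigma_4=1$,
\begin{equation}\label{LastLetter}
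B_\iota=u_{\sigma_5\phi^++(1-\sigma_5)\lambda^2\phi^-}\;g_{\ell^+}.
\end{equation}
Thus \eqref{Word} agrees with the outside values near both ends of a station. Passages with $\chi'=0$ have no effect. So near any point $B_\iota$ is given by a fixed formula involving at most $A$ entry points, starting from one near which $\chi=1$. This proves smoothness. The claim about dependence follows from Lemma \ref{LmTubes}(c) at stages $k$ and $k+1$.

Since $|X\Lambda^{k+1}_\iota|\le CL_{k+1}/T_{k+1}$, each of the numbers $\ell,\ell^\pm$ differs from $\Lambda^{k+1}_\iota(z)$ by at most
\begin{equation}\label{Slope}
CT_kL_{k+1}/T_{k+1}\le CL_k/k^3.
\end{equation}
The derivatives of $\ell$, $\ell^\pm$, $\omega$ and $\Lambda_\iota^{k+1}$ are bounded by powers of $T_{k+1}$, and $\phi,\phi^\pm\prec L_k/k$. This completes B1.

The quantities $\phi^-,\ell^-,\lambda,b,\omega$ are constant during a passage. While $\sigma_n$ varies, the factors of $W$ to the left of the one containing $\sigma_n$ are trivial. Hence $(XB_\iota)B_\iota^{-1}$ is a multiple of $U^-$ for $\tau/T_k\in J_1\cup J_3$, is a multiple of $U^+$ for $\tau/T_k\in J_2\cup J_4\cup J_5$, and vanishes elsewhere. It also vanishes where $\chi'=0$, while $\chi_5=1$ near $\supp\chi'$. This gives B2.

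For a base channel $\phi=0$. So $B_\iota(z)\ne1$ forces $\kappa_\iota^{k+1}$ to be nonzero somewhere on $R^{[-AT_k,0]}z$. This gives B3.

Let $\iota$ be a base channel and $f^\pm_\iota(z)\ne0$. Then $z$ is in one of the last two stations of the $i$-th tube, and $\chi_2\neq0$, so $\chi_3=1$. Earlier in the same tube the orbit passed the station $\cS$ of $\iota'$, with some entry point $w'$. By \eqref{Update},
$$B_{\iota'}(z)=u_{\Xi_\cS(w')}\,g_{\Lambda^{k+1}_{\iota'}(w')}.$$
By B3, $w'$ lies in a $(k+1)$-station of $\iota$, so $\Lambda_{\iota'}^{k+1}(w')=0$. Neither the $i$-th tube nor $\Xi_\cS$ depends on $z_i$. This gives B4.

For B5, take $E=1$ and $\psi=\phi$ outside the stations. Inside, take $E=W$ and $\psi=\phi^-$ if $\sigma_5=0$, and use \eqref{LastLetter} if $\sigma_5>0$. The bound on $E$ follows from \eqref{Slope}. Each of $\phi,\phi^\pm$ has boundedly many nonzero coefficients, which are positive and sum to $N_k$. By \eqref{Slope} again, $\psi$ has a coefficient of size at least $N_ke^{-CL_k/k^3}\ge N_k^{1/2}$.
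\end{proof}

\subsection{The conjugacy}
Define
$$\theta_k=\prod_{\iota\text{ base}}[B_\iota]_\iota,\qquad \Theta_k=\prod_{\iota\text{ fiber}}[B_\iota]_\iota,$$
and define $\theta'_k,\Theta'_k$ in the same way with $B'_\iota$ in place of $B_\iota$. By B3, each factor of $\theta_k$ or $\theta_k'$ is supported in the $(k+1)$-stations of its own channel, and it preserves them. Hence the factors commute, and each of $\theta_k,\theta_k'$ changes at most one coordinate of any given point. The maps $\Theta_k,\Theta_k'$ fix the base coordinates. Set
$$p_k=\gamma_k\,\Theta'_k\,\theta'_k.$$
By B1, $p_k\prec L_k$. We claim that
\begin{equation}\label{Regroup}
p_k\,\gamma_{k+1}=\gamma_k\,\Theta_k\,\theta_k.
\end{equation}
Indeed, on a $(k+1)$-station of a base channel we have $\theta'_k\gamma_{k+1}=\theta_k$ and $\Theta_k'=\Theta_k$. On a $(k+1)$-station of a fiber channel we have $\theta_k=\theta_k'=\mathrm{id}$ and $\Theta_k'\gamma_{k+1}=\Theta_k$. Off these stations $\gamma_{k+1}=\mathrm{id}$ and $B'_\iota=B_\iota$.

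The next lemma is the reason for the convergence of the scheme.

\begin{lemma}\label{LmSmall}
There is a vector field $V_k\prec L_k/k$ such that
$$(p_k\gamma_{k+1})_*X=(\gamma_k)_*X+e^{-L_k}V_k.$$
\end{lemma}

\begin{proof}
Let $V_\iota=f_\iota^+U^+_\iota+f_\iota^-U^-_\iota$ and $V_k=\sum_\iota V_\iota$. By \eqref{Push} and the disjointness of supports, $(\theta_k)_*X=X+\sum_{\iota\text{ base}}V_\iota$. Similarly $(\Theta_k)_*X=X+\sum_{\iota\text{ fiber}}V_\iota$. By B1 and B4, $(\Theta_k)_*V_\iota=V_\iota$ for base channels. Hence $(\Theta_k\theta_k)_*X=X+V_k$.

By B2, near $\supp f_\iota^\pm$ the map $\gamma_k$ acts by the constant element $g_{\mp L_k}$ in the channel $\iota$. This multiplies $U_\iota^\pm$ by $e^{-L_k}$. It leaves $f_\iota^\pm$ unchanged, since this function does not depend on the coordinate being moved. So $(\gamma_k)_*V_k=e^{-L_k}V_k$, and \eqref{Regroup} gives the result.
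\end{proof}

We also record the form of $p_k$. Write $z=(x,y)$ for the base and fiber parts of $z$.

\begin{lemma}\label{LmSkew}
The base part of $p_k(x,y)$ is $\bar p_k(x)$, where $\bar p_k$ is a nonrandom volume preserving diffeomorphism. If the coordinates in $I_{k+2}$ are fixed, then the $I_{k+1}$-component of $\bar p_k$ is a volume preserving diffeomorphism of $Y^{I_{k+1}}$.
\end{lemma}

\begin{proof}
The functions $\Lambda_\iota^k$ depend only on $I_{k+1}$. So $\gamma_k$ induces volume preserving maps of the base and of $Y^{I_{k+1}}$, and the first claim follows. For the second, order the commuting factors of $\theta_k'$ so that those moving coordinates in $I_{k+1}$ act first. They preserve volume on $Y^{I_{k+1}}$ when the coordinates in $I_{k+2}$ are fixed. The remaining factors do not change the coordinates in $I_{k+1}$.
\end{proof}

\section{The limit flow}

Let $H_k=p_{k_0}\cdots p_k$, and let $\Phi^t_k$ be the flow of $X_k=(H_k\gamma_{k+1})_*X$.

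\begin{proposition}\label{PrLimit}
For every value of the variables, $X_k$ converges in $C^\infty$. The flow $\Phi^t$ of the limit field preserves $\zeta$ and has zero topological entropy. For large $k$ and $|t|\le2AT_k$,
\begin{equation}\label{Approx}
\Lip(\Phi_k^t)\le e^{CL_k},\qquad \sup_zd(\Phi^tz,\Phi_k^tz)\le e^{-L_{k+1}/4}.
\end{equation}
\end{proposition}

\begin{proof}
The chain rule gives $\ln\|H_k\|_{C^r}\le\ln\|H_{k-1}\|_{C^r}+C_rL_k$, so $H_k\prec L_k$. By Lemma \ref{LmSmall}, $X_k-X_{k-1}=e^{-L_k}(H_{k-1})_*V_k$. Since $L_{k-1}\le L_k/k$,
\begin{equation}\label{Cauchy}
\|X_k-X_{k-1}\|_{C^r}\le\exp(-L_k+C_rL_k/k).
\end{equation}
Thus the divergence free fields $X_k$ converge in $C^\infty$ to a field $X_\infty$.

Let $|t|\le2AT_k$. If the segment from $z$ to $R^tz$ meets $\supp\Lambda^{k+1}_\iota$, then it lies in a $(k+1)$-station of $\iota$. In that case, near $z$,
$$\gamma_{k+1}R^t\gamma_{k+1}^{-1}=R^t\circ\big[g_{\Lambda^{k+1}_\iota\circ R^t-\Lambda^{k+1}_\iota}\big]_\iota.$$
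If the segment meets none of these supports, the left side equals $R^t$ near $z$. By \eqref{Slope} this map is $e^{CL_k}$-Lipschitz. Conjugating by $H_k$ gives the first bound in \eqref{Approx}. Differentiating $\Phi_k^{t-s}\Phi^sz$ in $s$, we get
$$d(\Phi^tz,\Phi_k^tz)\le|t|\,e^{CL_k}\|X_\infty-X_k\|_{C^0},$$
and the second bound follows from \eqref{Cauchy}.

Fix $\eps>0$. By \eqref{Approx}, for large $k$ any $\eps e^{-CL_k}$-net in $Z$ is $(T_k,3\eps)$-spanning for $\Phi^1$. There is such a net with $e^{O(L_k)}$ points, and $L_k=o(T_k)$. Topological entropy can be computed with a lower limit in time, so it vanishes.
\end{proof}

\part{Mixing and the Central Limit Theorem}

\section{Equidistribution of separated points}

\begin{definition}
Points $y,y'\in Y$ are {\em $k$-apart} if $d(R^sy,y')>\delta_k$ for all $|s|\le AT_k$. Points $z,z'\in Z$ are {\em $k$-separated} if $z_j,z'_j$ are $k$-apart for at least four base coordinates $j$ of stage $k$.
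\end{definition}

Maps of $Z$ act diagonally on tuples $\bz=(\bx,\by)\in Z^m$. For a function $a$ on $Z^m$ put
$$(\cA_ka)(\bx,\by)=\int a(\bar p_k\bx,\by')\,d\by',$$
where $d\by'$ is the Haar probability measure on the fiber coordinates of all $m$ points. This operator preserves the mean, and $\Lip(\cA_ka)\le e^{CL_k}\Lip(a)$.

\subsection{One stage}

\begin{lemma}\label{LmOne}
If the points of $\bz\in Z^m$ are pairwise $k$-separated, then
$$|\E\,a(p_k\bz)-(\cA_ka)(\bz)|\le C_mN_k^{-c}\Lip(a).$$
\end{lemma}

\begin{proof}
Let $(x,y)$ be one of the points and $x'=\theta_k'x$. For $i\in I_k$, the $i$-th coordinate of $p_k(x,y)$ is obtained by applying to $y_i$ the two commuting elements
\begin{equation}\label{Output}
g_{\Lambda^k_{(i,e)}(x')}\,B'_{(i,e)}(x'),\qquad e=1,2.
\end{equation}

First we show that these $8m$ random points of $Y$ are independent. Different $i$ use different variables. Next take two points of the tuple. Since $\theta_k'$ changes at most one coordinate of each, their images are still $k$-apart in two base coordinates. The functions $\pi$ attached to a station involve all base coordinates but one, and their supports have diameter at most $\delta_k$. So no $\pi$ is nonzero on the backward orbit segments of length $AT_k$ of both images. By B5 the two points use disjoint sets of variables.

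Now consider one of these $8m$ points. The $k$-stations are disjoint, so $\Lambda^k_{(i,e)}(x')=0$ for some $e$. By B5 and \eqref{Output} the point equals $Eu_\psi y''$, where $E$ and $u_\psi$ act in the $e$-th factor and $y''$ does not depend on the variables occurring in $\psi$. Condition on all variables except one whose coefficient in $\psi$ is at least $N_k^{1/2}$. Then $u_\psi y''$ is uniformly distributed on a horocycle arc of length at least $N_k^{1/2}$. The map $E$ is $e^{CL_k/k^3}$-Lipschitz, and $e^{CL_k/k^3}=N_k^{o(1)}$. By Lemma \ref{LmHoro}, the expectation of a $1$-Lipschitz function of our point is within $CN_k^{-c}$ of its $\nu$-integral. It remains to replace the $8m$ independent points by $\nu$-distributed ones, one at a time.
\end{proof}

\begin{lemma}\label{LmProp}
Let $(z,z')$ be a random pair, independent of the variables of stage $k$, which fails to be $k$-separated with probability $\varpi$. Then $(p_kz,p_kz')$ fails to be $(k-1)$-separated with probability at most $\varpi+C\delta_{k-1}$.
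\end{lemma}

\begin{proof}
The block $I_k$ is part of the base at stage $k-1$. Consider
$$a(z,z')=\sum_{j\in I_k}\max\Big(0,\;2-\delta_{k-1}^{-1}\min_{|s|\le AT_{k-1}}d(R^sz_j,z'_j)\Big).$$
Then $a\ge1$ on pairs which are not $(k-1)$-separated, and $\Lip(a)\le C/\delta_{k-1}$. Since $\dim Y=12$, we have $\cA_ka\le CT_{k-1}\delta_{k-1}^{11}\le\delta_{k-1}$. Apply Lemma \ref{LmOne} on the event that $z,z'$ are $k$-separated, and note that $N_k^{-c}\le\delta_{k-1}^2$.
\end{proof}

\subsection{Three stages}

\begin{proposition}\label{PrThree}
Let $\bz\in Z^m$ be a random tuple independent of the variables of stages at most $k$. Suppose that each pair of its points fails to be $k$-separated with probability $O(\delta_k)$. Then
$$|\E\,a(H_k\bz)-\zeta^m(a)|\le C_m\,\delta_{k-2}^{1/2}\Lip(a).$$
\end{proposition}

\begin{proof}
Condition on the variables of stages at most $k-3$ and put $a_0=a\circ H_{k-3}$, so that $a(H_k\bz)=a_0(p_{k-2}p_{k-1}p_k\bz)$. By Lemma \ref{LmProp}, for $l=k,k-1,k-2$ the tuple to which $p_l$ is applied is pairwise $l$-separated outside an event of probability $O(\delta_l)$. It is also independent of the variables of stage $l$.

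Apply Lemma \ref{LmOne} for $l=k-2$, then $k-1$, then $k$. At step $l$ the test function has Lipschitz constant at most $e^{CL_{l-1}}\Lip(a)$. Since $L_{l-1}=o(L_l/l^2)$, the error at this step is
$$O\big((\delta_l+N_l^{-c})e^{CL_{l-1}}\Lip(a)\big)=O\big(\delta_l^{1/2}\Lip(a)\big).$$
Up to these errors, $\E\,a(H_k\bz)$ equals $\E\,(\cA_k\cA_{k-1}\cA_{k-2}a_0)(\bz)$.

We claim that $\cA_k\cA_{k-1}\cA_{k-2}a_0$ is constant, and hence equal to $\zeta^m(a)$. The function $\cA_{k-2}a_0$ does not depend on the block $I_{k-2}=I_{k+1}$. Its average $a_1$ over the block $I_{k-1}$ therefore depends only on $I_k$. So $\cA_{k-1}\cA_{k-2}a_0$ is the composition of $a_1$ with the $I_k$-component of $\bar p_{k-1}$. By Lemma \ref{LmSkew} at stage $k-1$, its average over the block $I_k$ is the constant $\int a_1$. This proves the claim.
\end{proof}

\subsection{Points on one orbit}
Let $P_k^t=H_k^{-1}\Phi^tH_k$. This flow preserves $\zeta$. It is the limit as $l\to\infty$ of the conjugates of $R^t$ by $p_{k+1}\cdots p_l\gamma_{l+1}$. Hence it depends only on the variables of stages greater than $k$.

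\begin{lemma}\label{LmOrbit}
Let $|t|\ge2AT_k$ and let $z$ be $\zeta$-distributed, independently of the variables. Then $z$ and $P_k^tz$ fail to be $k$-separated with probability at most $C\delta_k$.
\end{lemma}

\begin{proof}
Choose $l\ge k$ with $2AT_l\le|t|<2AT_{l+1}$. We first show that $z$ and $P_l^tz$ are always $l$-separated. Let $h=\gamma_{l+1}\Theta_{l+1}\theta_{l+1}$. By \eqref{Regroup}, $H_l^{-1}\Phi_{l+1}^tH_l=hR^th^{-1}$. So \eqref{Approx} gives
$$d(P_l^tz,hR^th^{-1}z)\le e^{CL_l-L_{l+2}/4}\le\delta_l.$$
The block $I_{l+2}$ belongs to the base at both stages $l$ and $l+1$. The map $h$ changes at most two coordinates in this block at $h^{-1}z$, and at most two at $R^th^{-1}z$. Hence $(hR^th^{-1}z)_j=R^tz_j$ for at least four $j\in I_{l+2}$. For $|s|\le AT_l$, \eqref{Dioph} gives
$$d(R^sz_j,R^tz_j)\ge\frac{c}{3AT_{l+1}}>2\delta_l.$$
So $z_j$ and $(P_l^tz)_j$ are $l$-apart for these $j$.

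Next, $P_{n-1}^t=p_nP_n^tp_n^{-1}$ and $p_n$ preserves $\zeta$. Thus $(z,P_{n-1}^tz)$ has the same law as $(p_nz,p_nP_n^tz)$. Applying Lemma \ref{LmProp} for $n=l,\dots,k+1$ bounds the probability in question by $C\sum_{n\ge k}\delta_n\le C\delta_k$.
\end{proof}

\section{Proof of Theorem \ref{ThZE}}

The next lemma is proven in Section \ref{ScCluster}.

\begin{lemma}\label{LmCluster}
Let $F^t$ be a smooth volume preserving diffeomorphism or flow on a closed manifold of dimension at least two. Suppose that for every $D$ the bound \eqref{AEM} holds, with $C$ depending also on $D$, whenever $\Delta\geq1$ and $\max|t_i-t_j|\le m\Delta^D$. Then $F$ is almost exponentially mixing and satisfies the classical CLT.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{ThZE}]
In view of Proposition \ref{PrLimit}, it suffices to show that $\Phi$ almost surely satisfies the hypothesis of Lemma \ref{LmCluster}. The same hypothesis then holds for each map $\Phi^t$, $t\ne0$.

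Fix $m\ge2$. For $\bt=(t_1,\dots,t_m)$ let $\mu_\bt$ be the image of $\zeta$ under $z\mapsto(\Phi^{t_1}z,\dots,\Phi^{t_m}z)$. Suppose that $|t_i-t_j|\ge2AT_k$ for $i\neq j$, and let $a$ be a real Lipschitz function on $Z^m$ with zero mean. Since $\Phi^tH_k=H_kP_k^t$,
$$\E\,[\mu_\bt(a)^2]=\E\,(a\otimes a)(H_k\bz),\qquad
\bz=(P_k^{t_1}z,\dots,P_k^{t_m}z,P_k^{t_1}z',\dots,P_k^{t_m}z'),$$
where $z,z'$ are independent and $\zeta$-distributed. The tuple $\bz$ is independent of the variables of stages at most $k$. A pair of its points from the same orbit is covered by Lemma \ref{LmOrbit}. A pair from different orbits has law $\zeta\times\zeta$, so it also fails to be $k$-separated with probability $O(\delta_k)$. Proposition \ref{PrThree}, for $2m$ points, gives
$$\E\,[\mu_\bt(a)^2]\le C_m\delta_{k-2}^{1/2}\Lip(a)^2.$$
Apply this to an orthonormal basis of eigenfunctions of the Laplacian on $Z^m$. Their Lipschitz constants and their number grow polynomially in the eigenvalue. Hence for a large integer $s=s(m)$ we get the Sobolev bound
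\begin{equation}\label{Sob}
\E\,\|\mu_\bt-\zeta^m\|_{H^{-s}}^2\le C_m\delta_{k-2}^{1/2}.
\end{equation}

Let $\eps_k=\delta_{k-2}^{1/(10m)}$. Consider the tuples $\bt\in(\eps_k\Z)^m$ with $|t_j|\le T_k^k$ and all gaps at least $2AT_k$. By \eqref{Sob}, the probability that $\|\mu_\bt-\zeta^m\|_{H^{-s}}>\eps_k$ for one of them is at most
$$C_mT_k^{km}\eps_k^{-m-2}\delta_{k-2}^{1/2}\le e^{C_mk^3}\delta_{k-2}^{3/10}.$$
This is summable in $k$. By the Borel--Cantelli lemma we can fix the variables so that, for every $m$, this event occurs for only finitely many $k$.

Now let $\bt$ be any tuple with large $\Delta$ and $\max|t_i-t_j|\le m\Delta^D$. We may assume that $t_1=0$. Choose $k$ with $3AT_k\le\Delta<3AT_{k+1}$. Then $m\Delta^D<T_k^k/2$, so $\bt$ is within $\eps_k$ of one of the tuples above. Therefore
$$|\mu_\bt(a)-\zeta^m(a)|\le C\eps_k\|a\|_{C^s}.$$
By mollification, the left side is also at most $C\eps_k^{\alpha/(s+\alpha)}\|a\|_{C^\alpha}$. Finally,
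$$\ln\frac1{\eps_k}=\frac{L_{k-2}}{10m(k-2)^2}\ge T_{k+1}\,e^{-C_mk\ln k}\geq\Delta^{1-o(1)},$$
because $\ln T_{k+1}\ge k^2\ln2$. Taking $a=a_1\otimes\dots\otimes a_m$ gives \eqref{AEM} for such $\bt$.
\end{proof}

\part{The $K$ example}

\section{Non Bernoullicity. Proof of Theorem \ref{ThK}}\label{ScK}

\subsection{The main reduction}
We use the following facts about loosely Bernoulli (LB) systems \cite{Fe,ORW}.
\begin{itemize}
\item Bernoulli shifts are LB. A special flow is LB if and only if its base is. Factors and ergodic compact group extensions of LB systems are LB.
\item Let $F$ be an LB map of zero entropy. For every finite partition, every $\eps>0$ and all large $n$, there is a set of measure at least $1-\eps$ on which any two names of length $n$ have a common subsequence of length at least $(1-\eps)n$.
\end{itemize}

\begin{proposition}\label{PrNotLB}
The map $\Phi^1$ from Theorem \ref{ThZE} is not LB.
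\end{proposition}

Before proving the proposition we deduce the theorem, using Katok's skew product.

\begin{proof}[Proof of Theorem \ref{ThK}]
Let $f$ be a hyperbolic automorphism of $\T^2$ and let $\varphi(x)=2+\cos2\pi x_1$. On $\T^2\times Z$ define
$$F(x,z)=(fx,\Phi^{\varphi(x)}z).$$
This map is $C^\infty$ and preserves volume. Katok \cite{Kat} proved that such a skew product over a volume preserving Anosov diffeomorphism is $K$ if the smooth fiber flow is weakly mixing and the smooth function $\varphi$ is not cohomologous to a constant. Here $\Phi$ is mixing, and the value of $\varphi$ at the fixed point $0$ differs from its mean. So $F$ is $K$.

Since $\varphi\ge1$, the ergodic sums of $\varphi$ at times $n_1,\dots,n_m$ are at least $\Delta=\min_{i\neq j}|n_i-n_j|$ apart. Applying \eqref{AEM} for $\Phi$ with $x$ fixed, we get
$$\int\prod_ja_j(F^{n_j}(x,z))\,d\zeta(z)=\prod_j\bar a_j(f^{n_j}x)+O\Big(e^{-\Delta^\beta}\prod_j\|a_j\|_{C^\alpha}\Big),$$
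where $\bar a_j(x)=\int a_j(x,z)\,d\zeta(z)$. The map $f$ is exponentially mixing of all orders on H\"older functions (see e.g. \cite{GS}). Hence $F$ is almost exponentially mixing, and Lemma \ref{LmCluster} gives the CLT.

Suppose that $F$ is Bernoulli. Then the special flow over $F$ with roof $\varphi$ is LB. It has $\Phi$ as a factor through $(x,z,s)\mapsto\Phi^sz$, so $\Phi$ is LB. The unit suspension of $\Phi^1$ is isomorphic to the product of $\Phi$ with the rotation flow on the circle. This is an ergodic circle extension of $\Phi$, so it is LB. Thus $\Phi^1$ is LB, contrary to Proposition \ref{PrNotLB}.
\end{proof}

\subsection{Proof of Proposition \ref{PrNotLB}}
A {\em path} starts at $(0,0)\in\Z^2$ and has steps $(1,0)$, $(0,1)$ or $(1,1)$; steps of the last kind are {\em diagonal}. Let $M(n,\epsilon)$ be the set of $(z,z')\in Z^2$ for which there is a path of $n$ steps, at most $\epsilon n$ of them not diagonal, such that $d(\Phi^iz,\Phi^jz')<\epsilon$ whenever a diagonal step starts at $(i,j)$. If $\Phi^1$ were LB, then a partition into sets of small diameter would give
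\begin{equation}\label{LB}
\zeta^2(M(n,\epsilon))\to1\quad\text{as }n\to\infty,\quad\text{for every }\epsilon>0.
\end{equation}
Take $n_1$ large and define
$$m_k=\lfloor n_k^{1/2}\rfloor,\quad n_{k+1}=m_kn_k,\quad \epsilon_1=\frac1{2n_1},\quad \epsilon_{k+1}=(1-n_k^{-1/4})\epsilon_k.$$
Then $\epsilon_k\ge\epsilon_1/2$ for all $k$. Let $b_k=\zeta^2(M(n_k,\epsilon_k))$. We show by induction that $b_k\le n_k^{-14}$, which contradicts \eqref{LB} for $\epsilon=\epsilon_1/2$.

For $k=1$ all steps must be diagonal. So $d(z,z')<\epsilon_1$, and $b_1\le Cn_1^{-\dim Z}\le n_1^{-14}$.

For the inductive step, let $\mathcal D(z,z')$ be the minimum, over paths of $n_k$ steps with at most $\epsilon_kn_k$ non diagonal ones, of the largest distance $d(\Phi^iz,\Phi^jz')$ at a diagonal step. The function $\mathcal D$ is $e^{Cn_k}$-Lipschitz, and $\epsilon_k-\epsilon_{k+1}\ge n_k^{-2}$. Hence there is $a:Z^2\to[0,1]$ with $\Lip(a)\le e^{Cn_k}$ which equals $1$ where $\mathcal D\le\epsilon_{k+1}$ and $0$ where $\mathcal D\ge\epsilon_k$. In particular $\zeta^2(a)\le b_k$.

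Let $(z,z')\in M(n_{k+1},\epsilon_{k+1})$, and cut the corresponding path into $m_k$ pieces of $n_k$ steps. At least $n_k^{-1/4}m_k$ pieces have at most $\epsilon_kn_k$ non diagonal steps. Let $(i,j)$ and $(i',j')$ be the starting points of the first and the last such piece. Then
$$\min(i'-i,\,j'-j)\ge n_k^{5/4}/4,\qquad a(\Phi^iz,\Phi^jz')=a(\Phi^{i'}z,\Phi^{j'}z')=1.$$
There are at most $n_{k+1}^4$ possible quadruples $(i,j,i',j')$. For each of them apply \eqref{AEM} with $m=2$ and $\beta=9/10$, first in $z$ and then in $z'$. This yields
$$b_{k+1}\le n_{k+1}^4\Big(b_k^2+C\exp\big(Cn_k-cn_k^{9/8}\big)\Big)\le2n_k^{6-28}\le n_{k+1}^{-14},$$
provided that $n_1$ is large enough. \qed

\part{Technical lemmas}

\section{Tubes. Proof of Lemma \ref{LmTubes}}\label{ScTubes}

\subsection{One coordinate}
We first find a constant $A'\ge1$ and, for each $T\ge1$, sixteen hypersurfaces $\Sigma_j^T\subset Y$ with functions $\rho_j^T\in C_c^\infty(\Sigma_j^T,[0,1])$ such that
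\begin{enumerate}
\item[(i)] the flow embeds $\bigsqcup_j\Sigma_j^T\times(-20T,20T)$ into $Y$;
\item[(ii)] for each $j$, every orbit segment of length $A'T$ meets $\{\rho^T_j=1\}$.
\end{enumerate}

Let $\eta=c_1/T$ with $c_1$ small, and take a maximal $\eta$-separated set $\{b\}$ in the manifold $K\backslash Y$. Choose, one after another, points $y_{b,j}$ in the $K$-orbit over $b$ so that
$$d(R^ty_{b,j},y_{b',j'})>10\eta\quad\text{for }|t|\le40T\text{ and }(b,j)\ne(b',j').$$
To see that this is possible, note that only the boundedly many pairs $(b',j')$ with $d(b,b')\le10\eta$ impose a condition on $y_{b,j}$. Each of them excludes a subset of the $K$-orbit which lies within $20\eta$ of a flow segment of length $80T$ in that orbit. Such a set has relative area $O(T\eta)=O(c_1)$.

Let $\Sigma_j^T$ be the union over $b$ of the open geodesic discs of radius $5\eta$ centered at $y_{b,j}$ and orthogonal there to the flow. Let $\rho_j^T$ be a rescaled radial bump on each disc, equal to $1$ up to radius $3\eta$ and to $0$ beyond $4\eta$. An orbit segment of length at most $40T$ cannot join two different discs. If it joins a disc to itself, then by \eqref{Dioph} its length is $O(\eta)$, and so it is trivial by transversality. This gives (i).

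Every point of $Y$ is within $\eta$ of the $K$-orbit over some $b$. By \eqref{Dioph}, its flow orbit comes within $2\eta$ of $y_{b,j}$ in time $O(T)$, and there it crosses the disc of radius $3\eta$. This gives (ii).

The maps $R^t$ belong to the compact group $K$, and the discs are uniformly smooth and transverse to the flow. So the flow box coordinates have bounded derivatives, while the derivatives of $\rho_j^T$ of order $r$ are $O(T^r)$.

\subsection{Several coordinates}
Pick three coordinates $i_1,i_2,i_3\in I_{k+1}$ and put $T^{(n)}=(A')^{n-1}T_k$. For each base coordinate $j$ choose $n<n'$ with $i_n,i_{n'}\neq j$. Let $\Sigma_j$ consist of the points $z$ with
$$z_{i_n}\in\Sigma_j^{T^{(n)}},\qquad z_{i_{n'}}=R^sw'\quad\text{for some }w'\in\Sigma_j^{T^{(n')}},\ |s|<2T^{(n')}.$$
Fix $\bar\rho\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$, and set
$$\rho_j(z)=\rho_j^{T^{(n)}}(z_{i_n})\;\rho_j^{T^{(n')}}(w')\;\bar\rho(s/T^{(n')}).$$
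Properties (c) and (d) are immediate. Each tube is embedded, by (i) in the coordinate $i_n$. Two different tubes use a common coordinate among $i_1,i_2,i_3$, and by (i) their projections to it are disjoint. This proves (a).

Along any orbit, $z_{i_{n'}}$ meets $\{\rho_j^{T^{(n')}}=1\}$ within time $A'T^{(n')}$. During the next $T^{(n')}\ge A'T^{(n)}$ units of time the last two factors of $\rho_j$ equal $1$, and $z_{i_n}$ meets $\{\rho_j^{T^{(n)}}=1\}$. This proves (b) with $A_0=(A'+1)(A')^2$. \qed

\section{Clusters and cumulants. Proof of Lemma \ref{LmCluster}}\label{ScCluster}

Let $t_1\le\dots\le t_m$, and let $\mathfrak g$ be the largest gap between consecutive times. We may assume that $\mathfrak g\ge2$ and $\|a_j\|_{C^\alpha}\le1$. One of the $m$ intervals $[\mathfrak g^{4^{-r-1}},\mathfrak g^{4^{-r}})$, $0\le r<m$, contains none of the gaps. For this $r$ put $\Delta'=\max(\Delta,\mathfrak g^{4^{-r}})$. Then $\Delta'\le\mathfrak g\le(\Delta')^{4^m}$, and every gap is either at least $\Delta'$ or less than $(\Delta')^{1/4}$.

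Cut at the gaps of the first kind. This gives at least two clusters, each of diameter at most $m(\Delta')^{1/4}$. The product of the functions $a_j\circ F^{t_j}$ over a cluster, viewed from the first time of that cluster, has H\"older norm at most $C\exp(C(\Delta')^{1/4})$. Apply the hypothesis to these products, with $D=4^m$ and an exponent in $(\max(\beta,\frac14),1)$. We obtain
\begin{equation}\label{Factor}
\int\prod_ja_j\circ F^{t_j}\,d\zeta=\prod_{\text{clusters }\mathcal C}\;\int\prod_{j\in\mathcal C}a_j\circ F^{t_j}\,d\zeta+O\big(e^{-(\Delta')^\beta}\big).
\end{equation}
Since $\Delta'\ge\Delta$, induction on $m$ gives \eqref{AEM} for all tuples.

Formula \eqref{Factor} remains valid when some of the $a_j$ are replaced by $1$. A joint cumulant is a fixed polynomial in the mixed moments, and it vanishes when these moments factor over a nontrivial partition. Hence the joint cumulant of the functions $a_j\circ F^{t_j}$ is $O(\exp(-\mathfrak g^{\beta4^{-m}}))$. This bound is summable, or integrable, over $t_2-t_1,\dots,t_m-t_1$.

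It follows that, for a H\"older function $a$ of zero mean, every cumulant of the ergodic sum or integral up to time $N$ is $O(N)$. After division by $\sqrt N$, the cumulants of order at least three tend to zero. The variance tends to $\sigma^2(a)$, the sum or integral over $t$ of $\zeta(a\cdot a\circ F^t)$. The method of moments gives the normal limit.

It remains to find an observable with positive variance. Let $d=\dim M$, and let $a\ge0$ be a standard smooth bump of height $1$ and radius $r$. Then $\zeta(a)=O(r^d)$ and $\|a\|_{C^1}=O(1/r)$. The terms $\zeta(a\cdot a\circ F^t)$ are nonnegative, and those with $|t|\le cr$ contribute at least $cr^{d+1}$. Subtracting $\zeta(a)^2$ over the range $|t|\le\ln^4(1/r)$ costs $O(r^{2d}\ln^4(1/r))$. By \eqref{AEM} with $\beta=1/2$, the covariances outside this range contribute less than any power of $r$. Since $d\ge2$, we get $\sigma^2(a-\zeta(a))>0$ for small $r$. \qed

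\end{document}
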